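\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bc}{\mathbf c}
\newcommand{\bp}{\mathbf p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\title{On the accuracy of defect free energy computations\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
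\maketitle

\begin{abstract}
We determine the error made when the formation free energy of a point defect is computed in a periodic cell of side $N$. For uniformly convex finite-range interactions with Lipschitz forces, in any dimension $d$ and at any temperature, we prove that the thermodynamic limit exists and is approached at the optimal rate $N^{-d}$. We also identify the coefficient of $N^{-d}$. The limit, and the free energy density of the perfect lattice, are shown to be infinitely differentiable in the strain. Computations for harmonic potentials confirm that the rate is sharp.
\end{abstract}

\section{Introduction}
The equilibrium concentration of a point defect in a crystal is governed by its formation free energy. This quantity is usually computed in a periodic cell, where the defect interacts with its own images through the elastic field and through long-wavelength vibrations. The resulting error is well understood at zero temperature. Much less is known for the anharmonic Gibbs measure, especially in more than one dimension.

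In this paper we determine that error for uniformly convex interactions. Let $\Lambda=(\Z/N\Z)^d$, and identify functions on $\Lambda$ with periodic functions on $\Z^d$. A displacement $u:\Lambda\to\R^n$ has the gradient $\nabla u(x)=(u(x+e_j)-u(x))_{j\le d}\in\R^{n\times d}$. A function of a strain field $\eta:\Z^d\to\R^{n\times d}$ is \emph{local} if it depends on finitely many values $\eta(x)$. We write $\tau_x\eta=\eta(x+\cdot)$, and use the maximum norm $|x|$ for sites. Given a local site potential $V$, a local defect potential $P$ and external forces $h:\Z^d\to\R^{n\times d}$, the energies of the perfect and the defective crystal are
\[
H(\eta)=\sum_{x\in\Lambda}V(\tau_x\eta),\qquad H^P(\eta)=H(\eta)+P(\eta)+(h_N,\eta).
\]
Here $h_N$ is the periodic field defined by $(h_N,\eta)=\sum_{x\in\Z^d,\,|x|<N}h(x):\eta(x)$. At macroscopic strain $A\in\R^{n\times d}$ the free energies are
\[
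F_N(A)=-\log\int e^{-H(A+\nabla u)}\,du,\qquad F^P_N(A)=-\log\int e^{-H^P(A+\nabla u)}\,du,
\]
where we integrate over periodic $u$ with $u(0)=0$. Our subject is the \emph{defect-formation free energy}
\[
G_N(A):=F_N^P(A)-F_N(A).
\]

Dobson, Duong and Ortner \cite{DDO} studied the chain $d=n=1$ with $V(\eta)=\psi(\eta(0))$ and a defect on one bond. They assumed that $\psi''$ and $(\psi+P)''$ are continuous and lie between positive constants. They obtained the rate $N^{-1}$ from a local central limit theorem, and left open both longer interaction ranges and higher dimensions. Chains at low temperature are treated in \cite{SL}, and first-order corrections to the equivalence of ensembles in \cite{CO}. For $d\ge2$ the rate $N^{-d}$ is known at zero temperature \cite{EOS}, and Braun, Duong and Ortner \cite{BDO} proved the rate $N^{-d}\log^5N$ in the harmonic approximation. These last two works allow non-convex potentials, but they do not treat the anharmonic Gibbs measure.

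The free energy density of the perfect lattice has been studied as the surface tension of the $\nabla\phi$ model. For scalar nearest-neighbour models with uniformly convex $\psi$, Armstrong and Wu \cite{AW} proved that it is $C^{2,\beta}$ when $\psi''$ is bounded and H\"older continuous. Armstrong and Dario \cite{AD} proved that it is $C^2$ when $\psi\in C^{1,1}$. More derivatives are available in a perturbative regime \cite{ABKM}. The conjecture that it is $C^\infty$ is recorded in \cite{AW}, where the version without regularity assumptions on $\psi$ is attributed to Sheffield. We prove it for uniformly convex $C^{1,1}$ potentials.

Our proof penalises the modes of wavelength above $\ell$ and differentiates in $\ell$, as in Wetterich's flow equation \cite{Wet}. The derivative is a second-order response, which we compute by linearising the Langevin dynamics, following \cite{HS,NS,AD}. The main estimate is an annealed gradient bound in the spirit of \cite{DO}. We prove it by the large-scale regularity scheme of \cite{AL,AS} and apply it to higher linearisations, as in \cite{AFK}. A preliminary Gaussian integration, related to the one-step renormalisation of \cite{CDM}, removes the need for a smooth potential.

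\subsection{Assumptions and main results}
The assumptions below are preserved when the energy is multiplied by a positive constant, so we have set the temperature to one. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ pairing and norm.

\begin{assumption}\label{ass:V}
$V$ has a Lipschitz gradient. There is $\kappa>0$ such that $u\mapsto H(\eta+\nabla u)-\frac\kappa2\|\nabla u\|^2$ is convex for all large $N$ and all periodic $\eta$.
\end{assumption}
\begin{assumption}\label{ass:P}
$P$ is Borel and locally bounded. Moreover $P\ge P_0$, where $P_0$ is local, has a Lipschitz gradient, and $H+P_0$ has the convexity property of Assumption \ref{ass:V}, possibly with a smaller constant.
\end{assumption}
\begin{assumption}\label{ass:h}
There is $b>0$ such that $\sum_{|x|>r}|h(x)|\le Cr^{-b}$ for $r\ge1$.
\end{assumption}

The potentials of \cite{DDO} satisfy the first two assumptions with $P_0=P$. Any locally bounded Borel $P$ that is bounded below is also allowed, convex or not. If $h$ has finite support, the terms $N^{-b}$ below can be dropped. All estimates hold for large $N$, uniformly for $A$ in bounded sets. For a quadratic form $Q$ on $\R^{n\times d}$ and $k\in\R^d$, let $Q[k]$ be the symmetric matrix with $\bc\cdot Q[k]\bc=Q(\bc\otimes k,\bc\otimes k)$ for $\bc\in\R^n$.

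\medskip\noindent{\bf Step 1: Thermodynamic limit.} The first result gives the limit and the rate.

\begin{theorem}\label{th:limit}
There exist $W,G_\infty\in C^\infty(\R^{n\times d})$ such that $N^{-d}(F_N(A)-F_N(0))\to W(A)$ and
\[
|G_N(A)-G_\infty(A)|\lesssim N^{-d}+N^{-b}.
\]
Moreover, $W''(A)[k]\ge\kappa|k|^2$ for all $k\in\R^d$.
\end{theorem}

\noindent{\bf Step 2: Finite-size correction.} Fix a smooth radial $\chi:\R^d\to[0,1]$ that equals $1$ for $|k|\le\frac12$ and $0$ for $|k|\ge1$. Define
\begin{equation}\label{eq:Z}
\cZ_A(Q):=\lim_{\eps\to0}\Big(\sum_{k\in2\pi\Z^d\setminus\{0\}}-\int_{\R^d}\frac{dk}{(2\pi)^d}\Big)\,\chi(\eps k)\tr\big(Q[k]\,W''(A)[k]^{-1}\big).
\end{equation}
We show in Section \ref{sec:final} that this limit exists.

\begin{theorem}\label{th:corr}
For every $\gamma<\min\{1,d/2\}$,
\[
G_N(A)=G_\infty(A)+\frac1{2N^d}\,\cZ_A\big(G_\infty''(A)-G_\infty'(A)\otimes G_\infty'(A)\big)+O\big(N^{-d-\gamma}+N^{-b}\big).
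\]
\end{theorem}

\noindent{\bf Interpretation.} The term $G_\infty'\otimes G_\infty'$ is the elastic interaction of the defect with its images, familiar from continuum theory \cite{Esh}. The term $G_\infty''$ is thermal. If $n=1$ and $W''(A)=\bar aI$, then $\cZ_A(Q)=-\tr Q/(d\bar a)$ by symmetry. For $d=1$ this gives a formula of Lebowitz--Percus--Verlet type \cite{LPV}. For computations, Theorem \ref{th:corr} shows that the extrapolation $(2^dG_{2N}-G_N)/(2^d-1)$ has error $O(N^{-d-\gamma}+N^{-b})$.

Neither term in Theorem \ref{th:limit} can be improved; see Section \ref{sec:harm}. In particular the rate $N^{-1}$, which \cite[Theorem 1.1]{DDO} states for all $h\in\ell^1$, needs a condition on the tail of $h$.

\subsection{Organisation of the paper}
Section \ref{sec:cg} introduces a smooth coarse-grained energy. Section \ref{sec:reg} proves the gradient bound for its linearised dynamics. The main theorems are proved in Section \ref{sec:tl}, and Section \ref{sec:harm} contains explicit computations.

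\section{Coarse-grained energy}\label{sec:cg}
Constants never depend on $N$ or on the lengths $\ell,r,s$ introduced below. On $\Lambda$, $|x|$ is the distance to $0$, and $-\Delta=\nabla^*\nabla$. A quantity \emph{decays rapidly} in $x$ if it is at most $C_S(1+|x|)^{-S}$ for every $S$.

We use the following facts about a probability density $e^{-U}$ with $U''\ge Q$, where $Q>0$ is a constant matrix. First, $\Var X\le\E(\partial X,Q^{-1}\partial X)$ \cite{BL}. Second, $e^{-U}$ is the image of the Gaussian with covariance $Q^{-1}$ under a map that is $1$-Lipschitz for the norm $(\cdot,Q\,\cdot)^{1/2}$ \cite{Caf}. By Gaussian isoperimetry \cite{Bor}, Lipschitz functions therefore have Gaussian tails.

\subsection{The penalised measure}
We call $\Phi=\Phi_0\,e^{-(h_N,\cdot)}$ \emph{admissible} if $h$ satisfies Assumption \ref{ass:h} and $\Phi_0$ is a local Borel function with $|\Phi_0|\le e^{-P_0}$, for some $P_0$ as in Assumption \ref{ass:P}. One example is $e^{-P-(h_N,\cdot)}$. Others, with $h=0$, are the components of the stress $\sigma=\partial H/\partial\eta(0)$, which grows at most linearly.

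From now on we replace $V$ by its convolution with an even product mollifier of width $N^{-d-1}$. This averages $H$ over shifts of $\eta$, so Assumption \ref{ass:V} is preserved. The new $V$ satisfies $|V^{(j)}|\le C_jN^{(d+1)(j-2)}$ for $j\ge2$. Uniformly in $\eta$,
\begin{equation}\label{eq:moll}
H\text{ changes by }O(N^{-d-2}),\qquad \sigma\text{ changes by }O(N^{-d-1}).
\end{equation}
Hence all Gibbs densities change by a factor $1+O(N^{-d-2})$, which does not affect our results.

For $1\le\ell\le N$ let $R_\ell$ be the Fourier multiplier with symbol $\hat R_\ell(k)=\ell^{-2}\chi(\ell k)$, $k\in(-\pi,\pi]^d$, and let $R'_\ell=R_\ell(1+R_\ell)^{-1}$. Both kernels are bounded by $C_S\ell^{-d-2}(1+|x|/\ell)^{-S}$ for every $S$. On pairs of displacements define the probability measure
\[
\mu_\ell(du,dv)\propto\exp\big(-H(A+\nabla u)-\tfrac12\|u-v\|^2-\tfrac12(v,R_\ell v)\big)\,du\,dv .
\]
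We write $\langle X\rangle_\ell$ or $\langle X\rangle_{N,\ell}$ for the expectation of $X(A+\nabla u)$. The $u$-marginal is proportional to $\exp(-H(A+\nabla u)-\frac12(u,R_\ell'u))$. Since $R_N$ acts only on the mean, $\langle\cdot\rangle_{N,N}$ is the expectation in the perfect crystal.

\begin{lemma}\label{lem:weight}
Let $a(x,y)$ decay rapidly in $x-y$ and satisfy $(\nabla w,a\nabla w)\ge c\|\nabla w\|^2$. Let $r\ge1$, and let $R$ be one of $r^{-2}$, $R_r$, $R_r'$. Put $\varpi=(1+\eps_0\varrho/r)^{-S}$, where $\varrho\ge0$ is $1$-Lipschitz and $\eps_0$ is small depending on $S\ge0$. Then, on $\Lambda$ or on $\Z^d$,
\[
\big(\varpi^2w,(\nabla^*a\nabla+R)w\big)\ge c'\big(\|\varpi\nabla w\|^2+r^{-2}\|\varpi w\|^2\big).
\]
\end{lemma}
\begin{proof}
For $\varpi=1$ this follows by Fourier transform. In general,
\[
|\varpi(x)/\varpi(y)-1|\le C\eps_0r^{-1}|x-y|\,(1+|x-y|/r)^S .
\]
By Schur's test, conjugation with $\varpi$ changes $\nabla$, $\nabla^*$ and $a$ by operators of norm $O(\eps_0/r)$, and changes $R$ by one of norm $O(\eps_0/r^2)$. Apply the unweighted inequality to $\varpi w$ and absorb these errors.
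\end{proof}

\begin{lemma}\label{lem:mom}
Let $\Phi$ be admissible. Then $\langle|\Phi_0|^q\rangle_\ell\le C$ for some $q>1$, and $\langle e^{p(h_N,\cdot)}\rangle_\ell\le C_p$ for all $p\in\R$. Replacing $h_N$ by a field $h'$ of bounded $\ell^1$ norm changes $\langle\Phi\rangle_\ell$ by at most $C\|h_N-h'\|_{\ell^1}$.
\end{lemma}
\begin{proof}
By \eqref{eq:moll} we may prove the moment bounds for the original potential. Translation invariance gives $\langle\nabla u\rangle_\ell=0$, so the second bound follows from Gaussian concentration.

For $q>1$ close to $1$, the energies $H+tP_0$, $0\le t\le q$, are uniformly convex with respect to $\|\nabla u\|$. Let $\E_t$ be the expectation under the $u$-marginal weighted by $e^{-tP_0}$. Let $m_y(t)=\E_t\nabla u(y)$, and let $m(t)$ be the maximum of $|m_y(t)|$ over the sites on which $P_0$ depends. The variance inequality gives $\Var_t\nabla u(y)\le C$ and $\Var_tP_0\le C(1+m)^2$. Hence $|m_y'|\le C(1+m)$, and $m\le C$ by Gronwall's lemma. Thus $\log\langle e^{-qP_0}\rangle_\ell=-\int_0^q\E_tP_0\,dt\le C$.

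The last claim follows by differentiating in the forces and using H\"older's inequality.
\end{proof}

\subsection{Smoothness of the coarse-grained energy}
We call a field of the form $\eta=A+\nabla v$ \emph{closed}. For closed $\eta$ put
\[
\tilde H(\eta)=-\log\int e^{-H(\eta+\nabla\zeta)-\|\zeta\|^2/2}\,d\zeta,\qquad
\nu_\eta(X)=e^{\tilde H(\eta)}\int X(\eta+\nabla\zeta)\,e^{-H(\eta+\nabla\zeta)-\|\zeta\|^2/2}\,d\zeta .
\]
The $v$-marginal of $\mu_\ell$ is proportional to $\exp(-\tilde H(A+\nabla v)-\frac12(v,R_\ell v))$, and $\nu_{A+\nabla v}$ is the conditional expectation given $v$. We abbreviate $\partial_y=\partial/\partial\eta(y)$.

\begin{lemma}\label{lem:smooth}
Let $X$ be a local Borel function and $q>1$, with $\nu_\eta(|X|^q)<\infty$ for all closed $\eta$. Then $\eta\mapsto\nu_\eta(X)$ extends to a smooth function $\tilde X$ of all periodic strain fields. For closed $\eta$, $m\ge1$, $S\ge0$ and any constant $X_0$,
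\[
|\partial_{y_1}\cdots\partial_{y_m}\tilde X(\eta)|\le C_{m,S}\,\nu_\eta(|X-X_0|^q)^{1/q}\prod_{i=1}^m(1+|y_i|)^{-S}.
\]
The same holds, with the same constants, if a linear function of $\eta$ is added to $H$.
\end{lemma}
\begin{proof}
\emph{Step 1: decay of cumulants.} The potential of $\zeta$ has Hessian $\nabla^*H''\nabla+1$. Let $Y,Y'$ each depend on $\zeta$ at boundedly many sites, the two sets of sites being at distance $L$. Suppose first that $Y$ and $Y'$ are Lipschitz. The Helffer--Sj\"ostrand formula reads $\Cov(Y,Y')=\int_0^\infty\E(\partial Y(\zeta_t),w_t)\,dt$. Here $\zeta_t$ is the stationary Langevin process and $w$ solves its linearisation with $w_0=\partial Y'(\zeta_0)$. Apply Lemma \ref{lem:weight} with $r=1$ and $\varrho$ the distance to the sites of $Y$. It gives $\|\varpi w_t\|\le e^{-ct}\|\varpi w_0\|$, so the covariance decays rapidly in $L$.

If $Y,Y'$ are only bounded, replace each by its conditional expectation given $\zeta$ outside its own sites. For large $L$ the covariance is unchanged. The new functions depend on boundedly many sites. They are Lipschitz, because their derivatives are conditional covariances of a bounded function with a Lipschitz one. By truncation we obtain
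\[
|\Cov(Y,Y')|\le C_S(1+L)^{-S}\|Y\|_{L^q}\|Y'\|_{L^p}\qquad\text{if }1/p+1/q<1 .
\]
For any splitting of its arguments into two groups, a joint cumulant is a finite sum of terms, each containing a covariance between products from the two groups. Split at the widest gap. It follows that a joint cumulant of $X$ and local functions $Y_i$ decays rapidly in the diameter of the union of their sites. The prefactor is $\|X-X_0\|_{L^q}\prod_i\|Y_i-\E Y_i\|_{L^p}$, with $p$ large.

\emph{Step 2: choice of gauge.} Represent $\Lambda$ by a cube centred at $0$. Let $w^\eta(z)$ be the sum of $\eta$ along the path from $0$ to $z$ that changes the coordinates in turn, and extend $w^\eta$ periodically. For a constant matrix $B$, the field $\xi^B=B-\nabla w^B$ has size at most $CN|B|$. It is supported on the bonds that leave the cube. Every closed $\eta$ equals $\xi^B+\nabla w$, where $B$ is the mean of $\eta$ and $w=w^\eta$. Shifting $\zeta$ by $w$ gives
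\[
\nu_\eta(X)=\frac{\int X(\nabla\zeta)\exp\big(-H(\xi^B+\nabla\zeta)-\frac12\|\zeta\|^2+(w,\zeta)\big)\,d\zeta}{\int\exp\big(-H(\xi^B+\nabla\zeta)-\frac12\|\zeta\|^2+(w,\zeta)\big)\,d\zeta}.
\]
We take this formula as the definition of $\tilde X$ for all $\eta$.

Its derivatives in $(w,B)$ are sums of joint cumulants of $X$ with variables $\zeta(z)$ and $\partial_B^jH$. The $\zeta(z)$ have bounded centred moments. Each $\partial_B^jH$ is a sum of at most $N^d$ local functions at distance at least $N/3$ from $0$, with centred moments at most polynomial in $N$. By Step 1, a derivative in $w(z_1),\dots,w(z_j)$ and $B$ decays rapidly in each $z_i$, and also in $N$ if $B$ occurs. Finally, $\partial_yw^\eta(z)$ is bounded and vanishes unless $|z|\ge|y|-1$, and $|y|\le N$. The chain rule gives the claim. A linear term in $H$ changes none of these bounds.
\end{proof}

Define the coarse-grained stress $J(\eta)(x)=\tilde\sigma(\tau_x\eta)$ and its derivative $a(\eta)=DJ(\eta)$. Since $\sigma$ is Lipschitz, its variance under $\nu_\eta$ is bounded. Hence, uniformly in closed $\eta$,
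\begin{equation}\label{eq:J}
\partial_{y_1}\cdots\partial_{y_m}J(\eta)(x)\text{ decays rapidly in each }y_i-x,\qquad m\ge1 .
\end{equation}
The gradient of $v\mapsto\tilde H(A+\nabla v)$ is $\nabla^*J$, and its Hessian is the symmetric operator $\nabla^*a\nabla$. This Hessian also equals $1-\Cov(\zeta)$, so the variance inequality gives
\begin{equation}\label{eq:coer}
\nabla^*a\nabla\ge1-(1-\kappa\Delta)^{-1}\ge c\,(-\Delta).
\end{equation}

\begin{lemma}\label{lem:Phi}
Let $\Phi$ be admissible and $0\le\beta<b$. Then $\nu_\eta(\Phi)$ has a smooth extension $\tilde\Phi$ such that, for some $q>1$ and all $m\ge1$,
\[
\sum_{y_1,\dots,y_m}\big(1+\max_i|y_i|\big)^\beta\,\big\|\partial_{y_1}\cdots\partial_{y_m}\tilde\Phi(A+\nabla v)\big\|_{L^q(\mu_\ell)}\le C_m .
\]
\end{lemma}
\begin{proof}
Let $\nu^t_\eta$ be defined with $H+t(h_N,\cdot)$ in place of $H$, and let $X_x(\eta)=\eta(x)$. Then
\[
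\nu_\eta(\Phi)=\nu^1_\eta(\Phi_0)\,\nu_\eta\big(e^{-(h_N,\cdot)}\big),\qquad
\log\nu_\eta\big(e^{-(h_N,\cdot)}\big)=-\int_0^1\sum_{x\in\Lambda}h_N(x):\nu^t_\eta(X_x)\,dt .
\]
Apply Lemma \ref{lem:smooth} to $\Phi_0$, and to $X_x$ with the origin moved to $x$. Since $\sum_x(1+|x|)^\beta|h_N(x)|\le C$, the product rule bounds each derivative by a deterministic kernel with a finite $\beta$-th moment, times
\[
\nu^1_\eta(|\Phi_0|^q)^{1/q}\,\nu_\eta\big(e^{-(h_N,\cdot)}\big)=\nu_\eta\big(|\Phi_0|^qe^{-(h_N,\cdot)}\big)^{1/q}\,\nu_\eta\big(e^{-(h_N,\cdot)}\big)^{1-1/q}.
\]
For $q$ close to $1$ this factor is bounded in $L^q(\mu_\ell)$, by Lemma \ref{lem:mom} and the inequalities of H\"older and Jensen.
\end{proof}

\section{Regularity of the linearised dynamics}\label{sec:reg}
For a source $\lambda:\Lambda\to\R^n$ and independent Brownian motions $\mathsf B(x)$, consider
\begin{equation}\label{eq:sde}
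dv=-\big(\nabla^*J(A+\nabla v)+R_\ell v-\lambda\big)\,dt+\sqrt2\,d\mathsf B .
\end{equation}
This is a finite-dimensional system whose drift is smooth, has bounded derivatives and is strongly monotone. Sending the initial time to $-\infty$ gives a unique stationary solution. Its law at each time is the $v$-marginal of $\mu_\ell$ weighted by $e^{(\lambda,v)}$. The solution is pathwise smooth in $(A,\lambda)$, and its derivatives are the bounded solutions of the differentiated equations.

We always evaluate at $\lambda=0$, where $v$ is stationary in $z=(t,x)$. Put
\[
\eta=A+\nabla v,\qquad a=a(\eta),\qquad\cP=\partial_t+\nabla^*a\nabla .
\]
For a random field $X$ let $[X]_p=\sup_z\|X(z)\|_{L^p}$, the norm being taken in probability. We write
\[
X\prec\Theta\quad\text{or}\quad X=O_\prec(\Theta)\qquad\text{if}\qquad[X]_p\le C_{p,\eps}N^\eps\Theta\ \text{ for all }p<\infty,\ \eps>0 .
\]
The same notation is used for deterministic quantities. It is compatible with products and with summable convolutions. The result of this section is the following.

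\begin{proposition}\label{prop:reg}
Let $w,f,g$ be almost surely bounded random fields on $\R\times\Lambda$ with $(\cP+R_\ell)w=\nabla^*f+g$. If $f\prec\Theta$ and $g\prec\Theta/\ell$, then $\nabla w\prec\Theta$ and $w\prec\ell^{d/2+1}\Theta$.
\end{proposition}

We need three auxiliary lemmas. For $1\le r\le\ell$ let $|z|_r=|t|/r^2+|x|/r$ and
\[
\|w\|_r^2=r^{-d-2}\int_\R\sum_{x\in\Lambda}(1+|z|_r)^{-2S}|w(z)|^2\,dt,
\]
with $S=d+2$ unless stated otherwise.

\begin{lemma}\label{lem:energy}
Let $R=r^{-2}$ or $R=R_r$, and let $w$ be a bounded solution of $(\cP+R)w=\nabla^*f+g$. For any $S\ge0$,
\[
r\|\nabla w\|_r+\|w\|_r+\Big(r^{-d}\sum_x(1+|x|/r)^{-2S}|w(0,x)|^2\Big)^{1/2}\le C\big(r\|f\|_r+r^2\|g\|_r\big).
\]
The same holds for the adjoint of $\cP$.
\end{lemma}
\begin{proof}
Test with $\varpi^2w$, where $\varpi=(1+\eps_0|z|_r)^{-S}$. Use Lemma \ref{lem:weight}, \eqref{eq:J}, \eqref{eq:coer} and $|\partial_t\varpi|\le C\eps_0r^{-2}\varpi$.
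\end{proof}

\begin{lemma}\label{lem:conc}
Let $I$ be a time interval of length $T\ge1$, and let $0<\vartheta\le1$. Let $X$ be a function of the path $\eta|_I$ with $|X(\eta^1)-X(\eta^2)|\le\|\eta^1-\eta^2\|_{L^2(I\times\Lambda)}^\vartheta$. Then $\|X-\E X\|_{L^p}\le C_pT^{\vartheta/2}$.
\end{lemma}
\begin{proof}
Put $\|w\|_*^2=\|\nabla w\|^2+\ell^{-2}\|w\|^2$. Change the initial value on $I$ by $w_0$ and the Brownian path by $\int\xi\,dt$. The change $w$ of the solution satisfies $\partial_tw+\nabla^*\hat a\nabla w+R_\ell w=\sqrt2\,\xi$, where $\hat a$ is an average of values of $a$. Testing with $w-w_0$ gives
\[
\int_I\|w\|_*^2\,dt\le CT\Big(\|w_0\|_*^2+\int_I\|\xi\|^2\,dt\Big).
\]
By \eqref{eq:coer}, the initial value is a $C$-Lipschitz image of a standard Gaussian for the norm $\|\cdot\|_*$. Hence $\eta|_I$ is a $C\sqrt T$-Lipschitz image of a Gaussian measure, for the Cameron--Martin norm. Apply Gaussian isoperimetry to the sets where $X$ lies above and below its median.
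\end{proof}

Let $\cK=r^{-2}(\cP+r^{-2})^{-1}$, and let $\theta=r^{-\gamma_0}$ with $\gamma_0\in(0,1)$ chosen below. Let $\Pi=\Pi_t\Pi_x$ be the moving average over a time interval of length $(\theta r)^2$ and a cube of side $\lceil\theta r\rceil$. Put
\[
\cM=\E[\Pi\cK\Pi],\qquad\cD=\Pi\cK\Pi-\cM .
\]
By stationarity, $\cM$ commutes with translations in space and time. Both $\cM$ and $\Pi\cK\Pi$ preserve constants.

\begin{lemma}\label{lem:avg}
There is $\gamma_0>0$ for which the following hold.

(i) The kernel of $\cD$ satisfies $\|\cD(z,z')\|_{L^p}\le C_{p,S}\,\theta\,r^{-d-2}(1+|z-z'|_r)^{-S}$ for all $p$ and $S$.

(ii) $\|\cM w\|_r\le C\|w\|_r$, and $r|\nabla\cM^{d+4}w(0)|+r^2|\partial_t\cM^{d+4}w(0)|\le C\|w\|_r$.
\end{lemma}
\begin{proof}
(i) We first prove a Meyers estimate \cite{Mey}: there is $p_0>2$ such that, for any path of closed fields,
\begin{equation}\label{eq:meyers}
\|\nabla\cK g\|_{L^{p_0}(\R\times\Lambda)}\le Cr^{-1}\|g\|_{L^{p_0}(\R\times\Lambda)} .
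\end{equation}
Let $a_+$ be a uniform bound for the $\ell^2$ operator norm of $a$. Let $\mathcal G=(\partial_t-a_+\Delta+r^{-2})^{-1}$, and let $\mathsf P$ be the orthogonal projection onto gradients. Then
\[
\nabla\cK g=\mathcal T\nabla\cK g+r^{-2}\nabla\mathcal Gg,\qquad\mathcal T=\nabla\mathcal G\nabla^*\,\mathsf P(a_+-a)\mathsf P .
\]
On $L^2$ we have $\|\nabla\mathcal G\nabla^*\|\le1/a_+$. The operator $\mathsf Pa\mathsf P$ is symmetric, so $\|\mathcal T\|\le1-c/a_+$ by \eqref{eq:coer}. On $L^4$ the operators $\nabla\mathcal G\nabla^*$ and $\mathsf P$ are bounded uniformly in $r$ and $N$, by the Marcinkiewicz multiplier theorem and transference \cite{Gra}, and $a$ is bounded by \eqref{eq:J}. By Riesz--Thorin interpolation, $\mathcal T$ is a uniform strict contraction on $L^{p_0}$ for some $p_0>2$. The heat kernel bound $\|\nabla e^{t\Delta}\delta_0\|_{\ell^1}\le Ct^{-1/2}$ gives $\|\nabla\mathcal G\|\le Cr$ on $L^{p_0}$, and \eqref{eq:meyers} follows.

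An entry of the kernel of $\Pi\cK\Pi$ has the form $X=(\pi_z,\cK\pi_{z'})$. The pairing is over $\R\times\Lambda$, and $\pi_z,\pi_{z'}$ are normalised indicators of boxes of volume about $(\theta r)^{d+2}$ near $z,z'$. Lemma \ref{lem:energy} gives, for every $S$,
\begin{equation}\label{eq:X1}
|X|\le C_S(\theta r)^{-d-2}(1+|z-z'|_r)^{-S}.
\end{equation}
By causality, $X$ depends only on $\eta|_I$, for an interval $I$ of length $T=Cr^2(1+|z-z'|_r)$. For two paths $\eta^1,\eta^2$ the resolvent identity gives
\[
X(\eta^1)-X(\eta^2)=r^2\big(\nabla\cK_2^*\pi_z,\,(a(\eta^2)-a(\eta^1))\nabla\cK_1\pi_{z'}\big).
\]
By \eqref{eq:J}, $|a(\eta^2)-a(\eta^1)|(x,y)\le C(1+|x-y|)^{-d-1}\delta(t,x)$, where
\[
\delta=\min\big\{1,(1+|\cdot|)^{-d-1}*|\eta^1-\eta^2|\big\}.
\]
Define $q_0$ by $1/p_0+1/q_0=1/2$. Then $\|\delta\|_{L^{q_0}}\le C\|\eta^1-\eta^2\|_{L^2}^{2/q_0}$ on $I\times\Lambda$. H\"older's inequality, Lemma \ref{lem:energy} with $S=0$ and \eqref{eq:meyers} yield
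\[
|X(\eta^1)-X(\eta^2)|\le C(\theta r)^{-(d+2)(1+1/q_0)}\|\eta^1-\eta^2\|_{L^2(I\times\Lambda)}^{2/q_0}.
\]
By Lemma \ref{lem:conc},
\[
\|X-\E X\|_{L^p}\le C_p\,\theta^{-2d-4}\,r^{-d-2-d/q_0}(1+|z-z'|_r)^{1/q_0}.
\]
The geometric mean of this bound and \eqref{eq:X1} proves (i), with $\gamma_0=d/(2q_0(2d+5))$.

(ii) By Lemma \ref{lem:energy}, $\cK$ and $r\nabla\cK$ are bounded for $\|\cdot\|_r$. Hence so are $\cM$ and $r\nabla\cM$. Taking expectations in $r^2\partial_t\cK=-r\nabla^*(ra\nabla\cK)+1-\cK$ gives $r^2\partial_t\cM=r\nabla^*\cM_1+\cM_2$, where $\cM_1,\cM_2$ are bounded and commute with translations. Difference operators commute with such operators, so $r^2\partial_t\cM^2$ is bounded. It follows that $(r^2\partial_t)^j(r\nabla)^i\cM^{d+4}$ is bounded whenever $i+2j\le d+4$. The one-dimensional Sobolev inequality, applied in each variable on $\{|z|_r\le1\}$, gives the pointwise bound.
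\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
For $p\ge2$ put
\[
M_p=[f]_p+\ell[g]_p,\qquad\cE_{r,p}=r^{-1}\sup_z\Big\|\inf_{\bc}\|\tau_zw-\bc\|_r\Big\|_{L^p},
\]
where $\bc$ ranges over constant vectors. By Minkowski's inequality, $\|\,\|\tau_zf\|_r\|_{L^p}\le C[f]_p$, and likewise for $g$.

\emph{Step 1: the scale $\ell$.} Lemma \ref{lem:energy} with $R=R_\ell$ gives
\[
\cE_{\ell,p}\le CM_p,\qquad[w]_p\le C\ell^{d/2+1}M_p,\qquad[R_\ell w]_p\le CM_p/\ell .
\]
The second bound proves the claim about $w$. By the third we may absorb $R_\ell w$ into $g$, and assume from now on that $\cP w=\nabla^*f+g$.

\emph{Step 2: from scale $r$ to scale $s\le r$.} Let $m=\|f\|_r+r\|g\|_r$. For every constant $\bc$,
\begin{equation}\label{eq:shift}
(\cP+r^{-2})(w-\bc)=\nabla^*f+g+r^{-2}(w-\bc).
\end{equation}
Lemma \ref{lem:energy} gives $\|w-\cK w\|_r\le Crm$ and $r\|\nabla w\|_r\le C(\|w-\bc\|_r+rm)$. Since $\partial_tw=\nabla^*(f-a\nabla w)+g$, and $\Pi_x\nabla^*$ has norm $O(1/(\theta r))$,
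\[
\|w-\Pi w\|_r\le C\theta r\|\nabla w\|_r+C(\theta r)^2\|\Pi_x\partial_tw\|_r\le C\theta\|w-\bc\|_r+Crm .
\]
The same bound holds for $w-\Pi\cK\Pi w=(w-\Pi w)+\Pi(w-\cK w)+\Pi\cK(w-\Pi w)$. Next, $\cD$ annihilates constants. Lemma \ref{lem:avg}(i) and the Cauchy--Schwarz inequality therefore give $[\cD w]_p\le C\theta r\,\cE_{r,2p}$. Together,
\[
\sup_z\big\|\,\|\tau_z(w-\cM w)\|_r\big\|_{L^p}\le Cr(\theta\,\cE_{r,2p}+M_p).
\]
As $\cM$ is bounded, the same holds for $w-\bar w$, where $\bar w=\cM^{d+4}w$.

Lemma \ref{lem:avg}(ii), applied to $\tau_zw-\bc$, gives $[\nabla\bar w]_p+r[\partial_t\bar w]_p\le C\cE_{r,p}$. Hence
\[
\|\bar w(z')-\bar w(z)\|_{L^p}\le Cs\,|z-z'|_s\,\cE_{r,p}.
\]
Using $\|\cdot\|_s\le(r/s)^{d/2+1}\|\cdot\|_r$ for $w-\bar w$, we conclude that
\begin{equation}\label{eq:step}
\cE_{s,p}\le C\cE_{r,p}+C(r/s)^{d/2+2}\big(r^{-\gamma_0}\cE_{r,2p}+M_p\big).
\end{equation}

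\emph{Step 3: iteration.} Fix $\eps>0$ and take $s=r^{1-\delta}$ with $\delta=\min\{\gamma_0,\eps\}/(d/2+2)$. Then \eqref{eq:step} gives $\cE_{s,p}\le C\cE_{r,2p}+CN^\eps M_p$. Starting from $r=\ell$, we reach a scale $s\le N^\eps$ after a number $j$ of steps that depends only on $\eps$. At that scale $\cE_{s,p}\le CN^\eps M_{2^jp}$. Finally, the fixed-time bound of Lemma \ref{lem:energy}, applied to \eqref{eq:shift} at scale $s$, gives $[\nabla w]_p\le Cs^{d/2+1}(\cE_{s,p}+M_p)$. Since $\eps$ is arbitrary, $\nabla w\prec\Theta$.
\end{proof}

\section{Thermodynamic limit}\label{sec:tl}
Put $\alpha=\min\{1,d/2\}$. We deduce both main theorems from the following statement about observables.

\begin{theorem}\label{th:obs}
For every admissible $\Phi$ there is $\varphi\in C^\infty(\R^{n\times d})$ such that, for every $\gamma<\alpha$,
\[
\langle\Phi\rangle_{N,N}=\varphi(A)+\frac1{2N^d}\cZ_A(\varphi''(A))+O\big(N^{-d-\gamma}+N^{-b}\big).
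\]
\end{theorem}

The proof has three steps. We construct $\varphi$ and $W$ in Proposition \ref{prop:crude}, compute the response to a long wave in Proposition \ref{prop:wave}, and integrate over $\ell$ in Section \ref{sec:final}.

\subsection{Existence and smoothness of the limit}
For a smooth function $\phi$ from a ball to a Banach space, the Landau--Kolmogorov inequality reads
\[
\|\phi^{(j)}\|_\infty\le C\|\phi\|_\infty+C\|\phi\|_\infty^{1-j/m}\|\phi^{(m)}\|_\infty^{j/m},\qquad j<m .
\]
Taking $m$ large gives the following principle, which we call \emph{interpolation in $A$}. Suppose that $\phi\prec\Theta$ with $\Theta\ge N^{-C}$, and that every $A$-derivative of $\phi$ is $\prec N^C$, with $C$ independent of the order. Then every $A$-derivative of $\phi$ is $\prec\Theta$.

We have $\langle\Phi\rangle_\ell=\E\tilde\Phi(\eta)$, where $\eta$ is evaluated at time $0$. We may differentiate under this expectation, because the derivatives are bounded in some $L^q$, $q>1$, locally uniformly in the parameters. Let $\Psi=(\ell^{-2}-\Delta)^{-1}(J(\eta)-\E J(\eta))$.

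\begin{lemma}\label{lem:tilt}
For $m\ge1$, the quantities $\partial_A^m\eta$, $\partial_A^mJ(\eta)$ and $\partial_A^m\langle\Phi\rangle_\ell$ are $\prec1$. Moreover, $\partial_Av$, $\nabla\partial_A\Psi$ and $\ell^{-1}\partial_A\Psi$ are $\prec\ell^{1-\alpha}$.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:sde} gives $(\cP+R_\ell)\partial^m_Av=-\nabla^*f_m$. In the direction $B$ we have $f_1=aB$. For $m\ge2$, $f_m$ is a sum of terms $D^jJ[\partial_A^{m_1}\eta,\dots,\partial_A^{m_j}\eta]$ with $1\le m_i<m$. Induction, \eqref{eq:J} and Proposition \ref{prop:reg} give $\partial^m_A\eta\prec1$ and $\partial_A^mv\prec\ell^{d/2+1}$. The chain rule, \eqref{eq:J} and Lemma \ref{lem:Phi} give the other two bounds of the first claim, and also $\partial_A^m\Psi\prec\ell^2$.

At a fixed point $z$, each of $v$, $\nabla\Psi$ and $\ell^{-1}\Psi$ has mean zero. Each is a Lipschitz function of $v$ for the norm $\|\cdot\|_*$ used in Lemma \ref{lem:conc}. By Plancherel's identity and \eqref{eq:J}, the square of the Lipschitz constant is at most
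\[
CN^{-d}\sum_k(\ell^{-2}+|k|^2)^{-1}\le C\ell^{2-2\alpha}\log(2\ell).
\]
By Gaussian concentration the three fields are $\prec\ell^{1-\alpha}$. Interpolation in $A$ gives the second claim.
\end{proof}

The next lemma compares two cells, using the coupling of Funaki and Spohn \cite{FS}.

\begin{lemma}\label{lem:local}
Fix $\eps\in(0,1)$, and let $\ell=N^{1-\eps}$ and $N\le N'\le2N$. Then
\[
|\langle\Phi\rangle_{N,\ell}-\langle\Phi\rangle_{N',\ell}|\le C_\eps(N^{-d-2}+N^{-b}).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:moll} and Lemma \ref{lem:mom}, we may use in both cells the same mollified potential and the forces $h\mathbf 1_{\{|x|\le N/5\}}$. Then $\Phi$ is the same function of the displacement in $\Omega=\{|x|\le N/4\}$.

Let $u,u'$ be the stationary Langevin processes of the two $u$-marginals, extended periodically to $\Z^d$ and driven by the same Brownian motions on $\{|x|<N/2\}$. Their difference $w$ has drift $-(\nabla^*\hat a\nabla+R'_\ell)w$, where $\hat a$ is an average of values of $H''$. Apply Lemma \ref{lem:weight} with $\varrho$ the distance to $\Omega$ and $S$ large. It\^o's formula and stationarity give
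\[
c\,\ell^{-2}\,\E\|\varpi w\|^2\le C\sum_{|x|\ge N/2}\varpi(x)^2\le CN^d(\ell/N)^{2S}.
\]
Hence $\E\|w\|_{\ell^2(\Omega)}\le C_KN^{-2K}$ for every $K$.

The potential $U$ of either marginal satisfies $\E(\partial_\xi U)^2=\E\,\partial_\xi^2U\le C\|\xi\|^2$. A translation by $\xi$ therefore changes that marginal by at most $C\|\xi\|$ in total variation. Take a test function of $u|_\Omega$ bounded by $1$, and convolve it with a Gaussian of width $N^{-K}$. This changes both expectations by $O(N^{d/2-K})$ and makes the function $N^K$-Lipschitz. So the laws of $u|_\Omega$ and $u'|_\Omega$ differ by $O(N^{d/2-K})$ in total variation. H\"older's inequality and Lemma \ref{lem:mom} finish the proof.
\end{proof}

We now differentiate in $\ell$. Clearly $\partial_\ell\langle\Phi\rangle_\ell=-\frac12\Cov(\Phi,(v,\partial_\ell R_\ell v))$. Expand the quadratic form in plane waves $\omega(x)=e^{ik\cdot x}$, $k\in\frac{2\pi}N\Z^d$. The mode $k=0$ is independent of $\nabla u$, and the other modes have mean zero. Each covariance is thus a third cumulant, that is, a second derivative in the source $\lambda$. With $\bp_1,\dots,\bp_n$ the standard basis of $\R^n$,
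\begin{equation}\label{eq:flow}
\partial_\ell\langle\Phi\rangle_\ell=-\frac1{2N^d}\sum_{0<|k|\le1/\ell}\partial_\ell\hat R_\ell(k)\sum_{i=1}^nT(k,\bp_i),\qquad
T(k,\bp):=\partial^2_\lambda\E\tilde\Phi(\eta)[\omega\bp,\bar\omega\bp].
\end{equation}
Derivatives are extended complex-multilinearly. Differentiating \eqref{eq:sde} in $\lambda$ gives
\begin{gather}
T(k,\bp)=\E\big(D^2\tilde\Phi[\nabla\dot v,\overline{\nabla\dot v}]+D\tilde\Phi[\nabla\ddot v]\big),\label{eq:T}\\
(\cP+R_\ell)\dot v=\omega\bp,\qquad(\cP+R_\ell)\ddot v=-\nabla^*D^2J[\nabla\dot v,\overline{\nabla\dot v}].\label{eq:resp}
\end{gather}
The sum in \eqref{eq:flow} has $O((N/\ell)^d)$ terms, and $|\partial_\ell\hat R_\ell|\le C\ell^{-3}$.

\begin{proposition}\label{prop:crude}
The limit $\varphi=\lim_N\langle\Phi\rangle_{N,N}$ exists and is smooth. For all $m\ge0$,
\begin{equation}\label{eq:crude}
\partial_A^m\big(\langle\Phi\rangle_\ell-\varphi\big)\prec\ell^{-d}+N^{-b}.
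\end{equation}
The limit $W$ of Theorem \ref{th:limit} exists, is smooth, and satisfies $W''[k]\ge\kappa|k|^2$ and
\begin{equation}\label{eq:W}
\partial_A\E J(\eta)-W''\prec\ell^{-d}.
\end{equation}
\end{proposition}
\begin{proof}
For $|\bp|=1$, Proposition \ref{prop:reg} gives $\nabla\dot v\prec\ell$ and then $\nabla\ddot v\prec\ell^2$. By Lemma \ref{lem:Phi}, $T\prec\ell^2$. Hence $\partial_\ell\langle\Phi\rangle_\ell\prec\ell^{-d-1}$, and so $\langle\Phi\rangle_{N,N}-\langle\Phi\rangle_{N,\ell}\prec\ell^{-d}$. Lemma \ref{lem:local} with $\eps$ arbitrarily small now gives
\[
\langle\Phi\rangle_{N,N}-\langle\Phi\rangle_{N',N'}\prec N^{-d}+N^{-b},\qquad N\le N'\le2N .
\]
By Lemma \ref{lem:tilt} and interpolation in $A$, the last two bounds hold for all $A$-derivatives. Summing over dyadic $N$ proves the first assertion and \eqref{eq:crude}.

Apply this to the stress of the original potential. Since $N^{-d}F_N'=\langle\sigma\rangle_{N,N}$, the limit $W$ exists and $W'$ is smooth. For the mollified stress we have $\E J(\eta)=\langle\sigma\rangle_\ell$, so $\E J(\eta)-W'\prec\ell^{-d}$ by \eqref{eq:moll}. Interpolation in $A$ gives \eqref{eq:W}.

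For the lower bound, let $k\in\Z^d$ and $B=\bc\otimes k$, and let $\eta_0,u$ be $N$-periodic. On the torus of side $MN$, with $\eps=2\pi/(MN)$, test Assumption \ref{ass:V} with the real and imaginary parts of $e^{i\eps k\cdot x}(\bc/(i\eps)+u(x))$. The gradient of this function is $e^{i\eps k\cdot x}(B+\nabla u+O(\eps))$. Letting $M\to\infty$ gives
\[
H''(\eta_0)[B+\nabla u,B+\nabla u]\ge\kappa\|B+\nabla u\|^2\ge\kappa N^d|B|^2 .
\]
So $H(A+tB+\nabla u)-\frac\kappa2N^dt^2|B|^2$ is jointly convex in $(t,u)$. Marginals of log-concave functions are log-concave \cite{BL}, so $W(A+tB)-\frac\kappa2t^2|B|^2$ is convex in $t$. Homogeneity and continuity extend the bound to all $k\in\R^d$.
\end{proof}

\subsection{Response to a long wave}
Fix $0<\beta<\min\{\alpha,b\}$. Put $\Gamma_\ell(k)=(W''[k]+\hat R_\ell(k))^{-1}$, so that $|\Gamma_\ell(k)|\le C\ell^2$.

\begin{proposition}\label{prop:wave}
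Let $0<|k|\le1/\ell$, let $\bp\in\R^n$, and put $\bc=\Gamma_\ell(k)\bp$. Then
\[
T(k,\bp)-\bc\cdot\varphi''[k]\bc\prec\ell^{-2-\beta}|\bc|^2 .
\]
\end{proposition}
\begin{proof}
By homogeneity assume $|\bc|=1$. Let $K_j=e^{ik_j}-1$ and $B=\bc\otimes K$, so that $B=i\,\bc\otimes k+O(\ell^{-2})$. In this proof a prime on $v,\eta,J,\Psi$ denotes the $A$-derivative in the direction $B$. Thus
\[
\eta'=B+\nabla v',\qquad J'=a\eta',\qquad\partial_tv'+\nabla^*J'+R_\ell v'=0 .
\]
Since $|B|\le C/\ell$, Lemma \ref{lem:tilt} gives $\eta'\prec\ell^{-1}$ and $v',\nabla\Psi',\ell^{-1}\Psi'\prec\ell^{-\alpha}$.

\emph{Step 1: first-order response.} Consider the two-scale expansion $w=\omega(\bc+v')$. Its gradient is $\nabla_jw=\omega(\eta'_j+K_jv'(\cdot+e_j))$. Using \eqref{eq:J} and $|\omega(x)-\omega(y)|\le C|x-y|/\ell$, we get
\begin{equation}\label{eq:gradw}
\nabla w=\omega\eta'+O_\prec(\ell^{-1-\alpha}),\qquad a\nabla w=\omega J'+O_\prec(\ell^{-1-\alpha}).
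\end{equation}
The discrete product rule gives $\nabla^*(\omega J')=\omega\nabla^*J'+\omega\sum_j\bar K_jJ'_j(\cdot-e_j)$. Also $R_\ell(\omega\bc)=\omega\hat R_\ell(k)\bc$, while $R_\ell(\omega v')$ and $R_\ell v'$ are $\prec\ell^{-2-\alpha}$. The equation for $v'$ therefore yields
\[
(\cP+R_\ell)w=\omega\Big(\sum_j\bar K_jJ_j'(\cdot-e_j)+\hat R_\ell(k)\bc\Big)+\nabla^*O_\prec(\ell^{-1-\alpha})+O_\prec(\ell^{-2-\alpha}).
\]
Now write $J'=\E J'+\nabla^*\nabla\Psi'+\ell^{-2}\Psi'$. Recall that $|K|\le1/\ell$, and note that $\omega\nabla^*Y-\nabla^*(\omega Y)$ is of size $|Y|/\ell$. So the two terms containing $\Psi'$ produce errors of the two types already present. By \eqref{eq:W}, $\sum_j\bar K_j\E J'_j=W''[k]\bc+O_\prec(\ell^{-3})$. Hence
\[
(\cP+R_\ell)(w-\dot v)=\nabla^*O_\prec(\ell^{-1-\alpha})+O_\prec(\ell^{-2-\alpha}).
\]
Proposition \ref{prop:reg} and \eqref{eq:gradw} give
\begin{equation}\label{eq:first}
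\nabla\dot v=\omega\eta'+O_\prec(\ell^{-1-\alpha}).
\end{equation}

\emph{Step 2: second-order response.} The derivative $v''=\partial_A^2v[B,\bar B]$ solves
\[
(\cP+R_\ell)v''=-\nabla^*D^2J[\eta',\bar\eta'] .
\]
Since $|\omega(y)\bar\omega(y')-1|\le C|y-y'|/\ell$, estimates \eqref{eq:J} and \eqref{eq:first} give
\[
D^2J[\nabla\dot v,\overline{\nabla\dot v}]-D^2J[\eta',\bar\eta']\prec\ell^{-2-\alpha}.
\]
By \eqref{eq:resp} and Proposition \ref{prop:reg}, $\nabla\ddot v-\nabla v''\prec\ell^{-2-\alpha}$. Insert this bound and \eqref{eq:first} into \eqref{eq:T}. Lemma \ref{lem:Phi} and $|\omega(y)\bar\omega(y')-1|\le C(|y-y'|/\ell)^\beta$ give
\[
T(k,\bp)=\E\big(D^2\tilde\Phi[\eta',\bar\eta']+D\tilde\Phi[\nabla v'']\big)+O_\prec(\ell^{-2-\beta}).
\]
The expectation on the right equals $\partial_A^2\langle\Phi\rangle_\ell[B,\bar B]$. By \eqref{eq:crude} it is $\bc\cdot\varphi''[k]\bc+O_\prec(\ell^{-2-\beta})$.
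\end{proof}

\subsection{The finite-size correction}\label{sec:final}
We first examine the lattice sum \eqref{eq:Z}. Write
\[
\mathcal S_\eps\phi=\sum_{k\in2\pi\Z^d\setminus\{0\}}\phi(\eps k)-\frac1{(2\pi)^d}\int\phi(\eps k)\,dk .
\]
If $\phi\in C_c^\infty(\R^d)$ and $\phi(0)=0$, Poisson summation gives $\mathcal S_\eps\phi=O(\eps^K)$ for every $K$. The function $g(k)=\tr(Q[k]W''[k]^{-1})$ is smooth away from $0$ and homogeneous of degree zero. For $t\in[\frac12,1]$ we therefore have
\[
\mathcal S_\eps(\chi g)-\mathcal S_{t\eps}(\chi g)=\mathcal S_\eps\big((\chi-\chi(t\,\cdot))g\big)=O(\eps^K).
\]
So the limit \eqref{eq:Z} exists, and $\mathcal S_\eps(\chi g)=\cZ_A(Q)+O(\eps^K)$. Now take $Q=\varphi''(A)$ and
\[
\Xi(k)=\tr\Big(\varphi''[k]\big(W''[k]^{-1}-(W''[k]+\chi(k))^{-1}\big)\Big).
\]
The function $\Xi-\chi g$ is smooth, has compact support and vanishes at $0$. Hence
\begin{equation}\label{eq:Xi}
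\mathcal S_\eps\Xi=\cZ_A(\varphi'')+O(\eps^K)\qquad\text{for every }K.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:obs}]
Insert Proposition \ref{prop:wave} into \eqref{eq:flow} and use $\partial_\ell\Gamma_\ell=-(\partial_\ell\hat R_\ell)\Gamma_\ell^2$. This gives
\[
\partial_\ell\langle\Phi\rangle_\ell=\frac1{2N^d}\sum_{k\ne0}\partial_\ell\tr\big(\varphi''[k]\Gamma_\ell(k)\big)+O_\prec(\ell^{-d-1-\beta}).
\]
Integrate from $\ell=N^{1-\eps}$ to $N$. Since $\Gamma_N(k)=W''[k]^{-1}$ for $k\ne0$, we obtain
\[
\langle\Phi\rangle_{N,N}=\langle\Phi\rangle_{N,\ell}+\frac1{2N^d}\sum_{k\in2\pi\Z^d\setminus\{0\}}\Xi(\ell k/N)+O_\prec(\ell^{-d-\beta}).
\]
By \eqref{eq:Xi}, this becomes
\[
\langle\Phi\rangle_{N,N}-\frac{\cZ_A(\varphi'')}{2N^d}=\langle\Phi\rangle_{N,\ell}+\frac1{2(2\pi\ell)^d}\int\Xi\,dk+O_\prec(\ell^{-d-\beta}).
\]
The same identity holds for any $N'\in[N,2N]$, with the same $\ell$. By Lemma \ref{lem:local}, the left sides for $N$ and $N'$ differ by $O_\prec(\ell^{-d-\beta})+O(N^{-b})$.

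If $b>\gamma$, choose $\beta>\gamma$. Otherwise $b<1\le d$, and any $\beta$ will do. In both cases the difference is $O(N^{-d-\gamma}+N^{-b})$ once $\eps$ is small. Summing over the sizes $2^jN$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:limit} and \ref{th:corr}]
The claims about $W$ are contained in Proposition \ref{prop:crude}. Take $\Phi=e^{-P-(h_N,\cdot)}$, so that $G_N=-\log\langle\Phi\rangle_{N,N}+O(N^{-d-2})$ by \eqref{eq:moll}. With probability at least $\frac12$, the strains on which $P$ depends and the sum $(h_N,A+\nabla u)$ are bounded by a constant. As $P$ is locally bounded, $\varphi\ge c>0$. Hence $G_\infty=-\log\varphi$ is smooth, and $\varphi''/\varphi=G_\infty'\otimes G_\infty'-G_\infty''$. Taking logarithms in Theorem \ref{th:obs} proves Theorem \ref{th:corr}, which implies the rate in Theorem \ref{th:limit}.
\end{proof}

\section{Explicit computations}\label{sec:harm}
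\subsection{Harmonic potentials}
Let $n=1$ and $V(\eta)=\frac12|\eta(0)|^2$. First take $h=0$ and $P(\eta)=\frac c2\eta_1(0)^2$ with $c>0$. In the perfect crystal $\eta_1(0)$ is Gaussian, with mean $A_1$ and variance $s_N=(1-N^{-d})/d$. Therefore
\[
G_N(A)=\frac12\log(1+cs_N)+\frac{cA_1^2}{2(1+cs_N)}=G_\infty(A)-\frac{\tr G_\infty''(A)-|G_\infty'(A)|^2}{2dN^d}+O(N^{-2d}).
\]
This agrees with Theorem \ref{th:corr}. The correction is nonzero at $A=0$, so the rate $N^{-d}$ is sharp in every dimension.

Next take $P=0$. Then $G_N(A)=\sum_{|x|<N}h(x)\cdot A-\frac12\|\mathsf Ph_N\|^2$, where $\mathsf P$ is the projection onto gradients. The part of $G_N-G_\infty$ that is odd in $A$ equals $-\sum_{|x|\ge N}h(x)\cdot A$. Let $h(x)=(1+|x|)^{-d-b}e_1$ for $x_1\ge0$, and $h(x)=0$ otherwise. At $A=e_1$ this odd part has exact order $N^{-b}$, so the second term in Theorem \ref{th:limit} is also necessary.

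\subsection{The nearest-neighbour chain}
Consider the chain of \cite{DDO} with $h=0$. Up to a constant, $W$ is then the Cauchy--Born energy of that paper. Let $m_P$ and $s_P$ be the mean and variance of the density proportional to $e^{-(\psi+P)(y)+W'(A)y}$, and let $s_0$ be the variance when $P=0$. Differentiating the formula for $G_\infty$ in \cite[Theorem 2.1]{DDO} gives
\[
G_\infty'=W''\,(A-m_P),\qquad G_\infty''=W'''\,(A-m_P)+(W'')^2(s_0-s_P).
\]
The approximation $G_N^{\rm cg}$ of \cite{DDO} replaces the rest of the chain by the energy
\[
(N-1)\Big[W\Big(A+\frac{A-y}{N-1}\Big)-W(A)\Big].
\]
By Taylor expansion and dominated convergence, $N(G_N^{\rm cg}-G_\infty)\to\frac12W''\,\big((A-m_P)^2+s_P-s_0\big)$. Comparison with Theorem \ref{th:corr} gives
\[
\lim_{N\to\infty}N\big(G_N-G_N^{\rm cg}\big)=-\frac{W'''(A)\,G_\infty'(A)}{2\,W''(A)^2}.
\]
So the two approximations differ at order exactly $N^{-1}$ unless $W'''G_\infty'=0$. A difference of this order was observed numerically in \cite{DDO}, for a quartic potential.

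\section{Conclusion}
For uniformly convex finite-range interactions in any dimension, the error of the periodic cell is of the order of its inverse volume. Its leading term is determined by the elastic constants and the first two strain derivatives of the defect-formation free energy. The proof needs no more regularity than Lipschitz forces.

We do not claim that the remainder exponent in Theorem \ref{th:corr} is optimal. Clamped boundaries in dimension $d\ge2$ and potentials with unbounded Hessian are not covered. Convexity of the bulk energy is used throughout. Without it several gradient Gibbs states may coexist \cite{BK}, so further hypotheses would be needed.

\end{document}
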